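\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{ques}[lem]{Question}
\newtheorem{remark}[lem]{Remark}
\newtheorem{dis}[lem]{Discussion}
\newtheorem{exam}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\edim}{edim}
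\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fitt}{Fitt}

\begin{document}

\title[Higher conormal modules and differentials]
{Higher conormal modules, K\"ahler differentials, \\
and the complete intersection property}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $I$ be a proper ideal of finite projective dimension in a Noetherian
local ring $R$. We prove that either $I$ is generated by a regular sequence,
or else the Betti numbers over $R/I$ of every component $I^n/I^{n+1}$,
$n \ge 1$, of the associated graded ring grow exponentially. We prove the
same alternative for the module of K\"ahler differentials of a local algebra
essentially of finite type over a field, provided the field has
characteristic zero or the algebra is smooth at some prime. In particular,
we prove the conjecture of Vasconcelos that finite projective dimension of
the module of differentials forces the algebra to be a complete
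intersection. Both results come from a bound, in terms of the grade of $I$,
for maps from $I/I^2$ to modules of subexponential growth. The main step is
to show that an ideal in the homotopy Lie algebra of $R \to R/I$ either is
finite dimensional or grows exponentially.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m,k)$ be a Noetherian local ring, let $I \subseteq \m$ be an ideal
and put $S = R/I$. The following $S$-modules are commonly used to test
whether $I$ is generated by a regular sequence:
\begin{enumerate}
\item the conormal module $I/I^2$,
\item the higher conormal modules $I^n/I^{n+1}$, which are the components of
the associated graded ring $G(I) = \bigoplus_{n \ge 0} I^n/I^{n+1}$, and
\item the module of differentials $\Omega_{S/K}$, in case $R$ is a
localization of a polynomial ring over a ring $K$.
\end{enumerate}

For a finitely generated $S$-module $N$, write
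$\beta_i(N) = \dim_k \Tor_i^S(N,k)$. The {\it curvature} of $N$ is
$$
\curv_S N = \limsup_{i \to \infty} \beta_i(N)^{1/i},
$$
and we say that the Betti numbers of $N$ {\it grow exponentially} if
$\curv_S N > 1$. Modules of finite projective dimension have curvature zero.
Modules with polynomially bounded Betti numbers have curvature at most one,
and by a theorem of Gulliksen these include all finitely generated modules
over a complete intersection. We refer to \cite{A2} for these notions.

Assume that $\pd_R S < \infty$. Ferrand \cite{F} and Vasconcelos \cite{V1}
proved that $I$ is generated by a regular sequence as soon as $I/I^2$ is
free. In \cite{V2} Vasconcelos conjectured that finite projective dimension
of $I/I^2$ is enough. He also conjectured that a local algebra $S$,
essentially of finite type over a field $K$ of characteristic zero, is a
complete intersection if $\pd_S \Omega_{S/K} < \infty$. For positively
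graded algebras in characteristic zero, Avramov and Herzog \cite{AHe} proved
both conjectures. Their method, which rests on the Euler derivation, also
gives exponential growth in that case, see \cite[Section 8.5]{A2}. Briggs
\cite{B} proved the first conjecture in general, and he showed that the
second would follow from the conjecture of Eisenbud and Mazur \cite{EM} on
symbolic squares. To our knowledge the second conjecture has remained open,
as has the exponential growth of either module for rings that are not graded.

Our starting point is the work of Heinzer, Kim and Ulrich \cite{HKU} on the
higher conormal modules of an $\m$-primary ideal. They show that these
modules are all free precisely when $G(I)$ has finite projective dimension
over a polynomial ring over $S$ that presents it, and they use this to
compare the Gorenstein and complete intersection properties of $G(I)$ with
those of the fiber cone. If $R$ is regular, the theorem of Ferrand and
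Vasconcelos shows that only parameter ideals satisfy their condition. We ask
how much of the condition is needed for this conclusion, and how badly it
fails for other ideals, of any height.

In Theorem \ref{conormal} we answer these questions for every ideal of
finite projective dimension. We prove that if $I$ is not generated by a
regular sequence, then the Betti numbers of $I^n/I^{n+1}$ grow exponentially
for {\it every} $n \ge 1$. The same holds for the Ratliff-Rush filtration
and for the integral closure filtration. Already for $n=1$ this is stronger
than the theorem of Briggs.

In Corollary \ref{vasconcelos} we prove the second conjecture of
Vasconcelos, together with its analogue in positive characteristic. Here too
we obtain exponential growth: if $K$ is a field of characteristic zero, or if
$K$ is any field and $S$ is smooth over $K$ at some prime, then $S$ is a
complete intersection if and only if $\curv_S \Omega_{S/K} \le 1$
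(Theorem \ref{field}). Theorem \ref{differentials} allows $K$ to be a
Noetherian ring, and it also treats exterior and symmetric powers of
$\Omega_{S/K}$ and the Jacobian ideal.

All of these results follow from Theorem \ref{main}. It states that if
$\alpha : I/I^2 \to N$ is $S$-linear and $\curv_S N \le 1$, then
$$
\rank_k (\alpha \otimes_S k) \le \grade I,
$$
with equality only if $I$ is generated by a regular sequence. Briggs
considers the case where $\pd_S N < \infty$ and $\alpha \otimes_S k$ is
injective, and it is this injectivity that calls for the conjecture of
Eisenbud and Mazur. We need only a lower bound for the rank of
$\alpha \otimes_S k$, and such a bound can be found by localizing.

The proof uses the homotopy Lie algebra $\pi$ of $R \to S$. In Section 2 we
adapt the argument of \cite{B} to attach to $\alpha$ an ideal of $\pi$ whose
size is bounded by the Betti numbers of $N$. We also record a finiteness
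statement of a kind that goes back to Avramov and Halperin \cite{AH}; Briggs,
Grifo and Pollitz \cite{BGP} give a version in terms of support varieties.
When $\pd_S N < \infty$, combining these two arguments is all that is
required. The passage to $\curv_S N \le 1$ takes up Section 3, where we prove
that every infinite dimensional ideal of $\pi$ grows exponentially
(Theorem \ref{growth}). For $\pi$ itself this is a theorem of Avramov
\cite{A1, A3}, modeled on work of F\'elix, Halperin and Thomas in rational
homotopy theory \cite{FHT1}. For ideals, the general results we know are
those that follow from finite depth, which give growth faster than any
polynomial \cite{FHJLT, FHT2}.

\section{Minimal models and maps from the conormal module}

We write $|x|$ for the degree of a homogeneous element $x$. A {\it free}
graded algebra is a polynomial algebra on variables of even degree tensored
with an exterior algebra on variables of odd degree. Derivations, commutators
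and tensor products follow the usual sign rule.

\begin{dis}\label{model}
Let $(R,\m,k)$ be a Noetherian local ring, let $I \subseteq \m$ be an ideal,
put $S = R/I$, and assume that $\pd_R S < \infty$. Let $A = R[X] \to S$ be a
{\it minimal model}, see \cite[Section 7.2]{A2} and \cite[Section 3]{A3}.
Thus $A$ is a differential graded (DG) algebra resolution of $S$, free on a
set $X = \bigcup_{q \ge 1} X_q$ with each $X_q$ finite. The differential
$\partial$ maps $X_1$ to a minimal generating set of $I$, which we may
prescribe, and for $q \ge 2$ it maps $X_q$ to cycles that minimally generate
$H_{q-1}(R[X_{<q}])$. Set
$$
C = k \otimes_R A = k[X] \quad \text{and} \quad \n = (X)C .
$$
Then $\partial C \subseteq \n^2$, and $H(C) = \Tor^R(k,S)$ is finite
dimensional. We identify $\n/\n^2$ with the span $kX$ of the variables.

Put $\pi^{q+1} = \Hom_k(kX_q,k)$ and $\pi = \bigoplus_{q \ge 2} \pi^q$. For
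$\xi \in \pi^{q+1}$ let $\delta_\xi$ be the derivation of $C$ that agrees
with $\xi$ on $X_q$ and vanishes on the other variables. The commutator
$\theta_\xi = [\partial, \delta_\xi]$ is a derivation of degree $-q-1$ that
commutes with $\partial$ up to sign. For $x \in X$ we have
$\theta_\xi(x) = \pm\delta_\xi(\partial x) \in \n$. Hence $\theta_\xi$
induces an endomorphism $\tau_\xi$ of $kX$. We use two known facts, both
valid in every characteristic.

\smallskip

(a) The space $\pi$ is a graded Lie algebra, the {\it homotopy Lie algebra}
of $R \to S$, with $[\xi,\xi'] = \pm\,\xi' \circ \tau_\xi$. Its universal
enveloping algebra is $U = \Ext_C(k,k)$. See \cite{A1}, and also \cite{AH},
\cite[Chapter 10]{A2} and \cite{B}. As in these sources, a graded Lie algebra
carries a squaring operation $\xi \mapsto \xi^{[2]}$ on elements of odd
degree, and subalgebras and ideals are graded and closed under this
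operation. By the Poincar\'e-Birkhoff-Witt theorem, an enveloping algebra is
free over the enveloping algebra of any subalgebra.

\smallskip

(b) There is an integer $m \ge 2$ such that, for every $n \ge 1$, any product
of $m$ cycles of positive degree in $C/(X_{<n})$ is a boundary. This is
Avramov's form of the mapping theorem, see \cite[Section 3]{A3}. We recall
the reason. The algebra $C/(X_{<n})$ is quasi-isomorphic to a stage $C'$ of
the acyclic closure of $k$ over $C$. As the acyclic closure is minimal
\cite[Thm.6.3.4]{A2}, the cycles of positive degree in $C'$ lie in $\n C'$.
Let $e = \pd_R S$. A product of more than $e$ such cycles then lies in the
ideal $(C_{>e} + \partial C_{e+1})C'$, which has no homology.
\end{dis}

The lifting of a derivation in the next proof is an idea of Briggs \cite{B}.

\begin{prop}\label{ideal}
With notation as in Discussion $\ref{model}$, let $N$ be a finitely generated
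$S$-module and let $\alpha : I/I^2 \to N$ be $S$-linear. There is an ideal
$\LL$ of $\pi$ such that$:$
\begin{enumerate}
\item for every $\psi \in \Hom_S(N,k)$, the functional that sends
$x \in X_1$ to $\psi\alpha(\partial_A x)$ belongs to $\LL^2$, and
\item $\dim_k \LL^{q+2} \le 2\max\{\beta_0(N), \ldots, \beta_q(N)\}$ for
every $q \ge 0$.
\end{enumerate}
If $\pd_S N < \infty$, then $\LL$ is finite dimensional.
\end{prop}

\begin{proof}
Let $\varepsilon : P \to N$ be a minimal semifree resolution of $N$ over $A$.
Then $S \otimes_A P$ is the minimal free resolution of $N$ over $S$. Therefore
$\overline P = k \otimes_R P$ has the form $C \otimes_k V$ with
$\dim_k V_q = \beta_q(N)$, and $\partial \overline P \subseteq \n \overline P$.

We construct an $R$-linear derivation $D : A \to P$ of degree $-1$ with
$\partial D = -D\partial$. For $x \in X_1$ choose $Dx \in P_0$ with
$\varepsilon(Dx) = \alpha(\partial x)$. Suppose $q \ge 2$ and $D$ has been
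defined on $R[X_{<q}]$, and let $x \in X_q$. If $q = 2$, then
$\varepsilon(D\partial x) = \alpha(\partial\partial x) = 0$. If $q > 2$, then
$D\partial x$ is a cycle of positive degree. In both cases $D \partial x$ is
a boundary, and we choose $Dx$ with $\partial Dx = -D\partial x$.

We also write $D$ for the induced derivation $C \to \overline P$, and we let
$D_0 : kX \to V$ be its reduction modulo $\n \overline P$. Let
$\LL_0 \subseteq \pi$ be the image of the transpose of $D_0$, that is, the
annihilator of $\ker D_0$. Then $\LL_0$ satisfies (1), and
$\dim_k \LL_0^{q+2} \le \beta_q(N)$.

We claim that $[\LL_0,\pi] \subseteq \LL_0$. Let $\xi = \psi D_0$, where
$\psi$ is a homogeneous functional on $V$, and extend $\psi$ to a $C$-linear
map $\widetilde\psi : \overline P \to C$. The derivations $\widetilde\psi D$
and $\delta_\xi$ of $C$ agree modulo $\n$, so on $\n^2$ they agree modulo
$\n^2$. Let $x \in \ker D_0$ be homogeneous. Then $Dx \in \n\overline P$, and
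hence $D\partial x = -\partial Dx \in \n^2 \overline P$. It follows that
$\delta_\xi(\partial x) \in \n^2$, which means that $\tau_\xi(x) = 0$. Thus
$[\xi,\xi'] = \pm\xi' \circ \tau_\xi$ vanishes on $\ker D_0$ for every
$\xi'$, and the claim is proved.

Let $\LL$ be the span of $\LL_0$ and the squares of its elements of odd
degree. (This differs from $\LL_0$ only in characteristic two.) The identity
$[\xi^{[2]},\xi'] = [\xi,[\xi,\xi']]$ shows that $\LL$ is an ideal. The
identity $(\xi+\xi')^{[2]} = \xi^{[2]} + \xi'^{[2]} + [\xi,\xi']$ shows that
it suffices to adjoin the squares of the elements of a basis. This gives (2)
and the last assertion.
\end{proof}

For the next result compare \cite{AH} and \cite{BGP}. We give a direct proof.

\begin{prop}\label{wang}
With notation as in Discussion $\ref{model}$, let $x_1, \ldots, x_i$ be
distinct elements of $X_1$ and let $\zeta_1, \ldots, \zeta_i \in \pi^2$ be the
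corresponding elements of the basis dual to $X_1$. If each $\ad \zeta_j$ is a
nilpotent operator on $\pi$, then $H(C/(x_1, \ldots, x_i))$ is finite
dimensional.
\end{prop}

\begin{proof}
Write $C' = C/(x_1, \ldots, x_{i-1})$ and $C'' = C'/(x_i)$. By induction on
$i$ we may assume that $H(C')$ is finite dimensional. Put
$\theta = \theta_{\zeta_i}$. This derivation has degree $-2$, so it
annihilates $X_1$ and acts on $C'$ and on $C''$.

By hypothesis $\tau_{\zeta_i}^e = 0$ for some $e \ge 1$. The Leibniz rule
gives $\theta^{le}(\n^l) \subseteq \n^{l+1}$ for $l \ge 1$. Since
$\theta(C) \subseteq \n$ and $\n^{q+1}$ is zero in degree $q$, we conclude that
\begin{equation}\label{nilp}
\text{for every $q$ there is $b$ with } \theta^b(C_{q+2b}) = 0 .
\end{equation}

As $x_i$ is a cycle of $C'$, there is an exact sequence of complexes
$$
0 \longrightarrow x_iC' \longrightarrow C' \longrightarrow C''
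\longrightarrow 0 ,
$$
in which $x_iC'$ is a shift of $C''$. Lift a cycle of $C''$ to an element
$z \in C'$ that does not involve $x_i$. Then $\partial z = x_iw$ with $w$ not
involving $x_i$, and $\theta(z) = \delta_{\zeta_i}(\partial z) = w$. Thus the
connecting homomorphism is $\pm\theta : H_{q+2}(C'') \to H_q(C'')$. It is
bijective for all large $q$. Now (\ref{nilp}) gives $H_q(C'') = 0$ for all
large $q$.
\end{proof}

\section{The growth of ideals in the homotopy Lie algebra}

Throughout this section we keep the notation of Discussion \ref{model}, and
$\dim$ means $\dim_k$. Our goal is Theorem \ref{growth}. The known proofs that
$\pi$ grows exponentially use fact (b): many variables in degree $n$ force
many more variables near some degree $jn$, because products of cycles have to
be killed. For an ideal $\LL$, the difficulty is that the new variables need
not correspond to elements of $\LL$. We return to $\LL$ by bracketing with
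finitely many fixed elements of $\LL$, and we show that a definite proportion
of the new variables survives this operation.

The first two lemmas provide these fixed elements. Lemma \ref{depth} is a
weak form of the depth theorem of F\'elix, Halperin, Jacobsson, L\"ofwall and
Thomas \cite{FHJLT}, and Lemma \ref{central} is the kind of consequence drawn
from it in \cite{FHJLT, FHT3}. We include proofs that cover our setting in all
characteristics.

\begin{lem}\label{depth}
We have $\Ext^i_U(k,U) \ne 0$ for some $i$.
\end{lem}

\begin{proof}
We work in the derived category of DG $C$-modules. If $H(M)$ is bounded below
and finite dimensional in each degree, then so is the $U$-module
$\Ext_C(M,k)$, and the two have the same initial degree. Starting with
$M_0 = C$, we construct triangles $M_{i+1} \to M_i \to K_i \to \Sigma M_{i+1}$
as follows. A minimal homogeneous generating set of $\Ext_C(M_i,k)$ defines a
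morphism from $M_i$ to a product $K_i$ of shifts of $k$, with finitely many
factors in each degree. The $U$-modules $F_i = \Ext_C(K_i,k)$ then form, up to
shifts, the minimal free resolution of $\Ext_C(C,k) = k$. Moreover
$\Ext_C(k,K_i) = \Hom_U(F_i,U)$.

Since $U^1 = 0$, the initial degree of $H(M_i)$ increases strictly with $i$.
Hence $C$ is the homotopy limit of the cones $Q_i$ of the morphisms
$M_i \to C$. There are triangles $K_i \to Q_{i+1} \to Q_i \to \Sigma K_i$.
They give a finite spectral sequence that converges to $\Ext_C(k,Q_{i+1})$ and
whose first page is the complex
$$
0 \to \Hom_U(F_0,U) \to \cdots \to \Hom_U(F_i,U) \to 0 .
$$
Suppose $\Ext_U(k,U) = 0$. Then this complex has homology only at its last
term. Hence $\Ext_C(k,K_i) \to \Ext_C(k,Q_{i+1})$ is surjective, and
$\Ext_C(k,Q_{i+1}) \to \Ext_C(k,Q_i)$ is zero. The Milnor exact sequence now
gives $\Ext_C(k,C) = 0$. On the other hand, let $e$ be the top degree of
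$H(C)$. Then $C$ is quasi-isomorphic to a quotient that vanishes in degrees
above $e$, so a nonzero class in $H_e(C)$ defines a nonzero morphism
$\Sigma^ek \to C$. This is a contradiction.
\end{proof}

\begin{lem}\label{central}
For every ideal $\LL$ of $\pi$ there is a positive integer $d$ such that no
nonzero homogeneous element of $\LL^{>d}$ commutes with all of $\LL^{\le d}$.
\end{lem}

\begin{proof}
Let $U^\vee$ be the graded dual of the left module $U$. For a subalgebra $\fh$
of $\pi$ put $T(\fh) = \Tor^{U\fh}(U^\vee,k)$. Its graded dual is
$\Ext_{U\fh}(k,U)$, so $T(\pi) \ne 0$ by Lemma \ref{depth}. The functor $T$
commutes with directed unions. If $\fh$ is an ideal of a subalgebra $\fh'$ and
$T(\fh) = 0$, then $T(\fh') = 0$ by the Hochschild-Serre spectral sequence. In
particular $T(\LL) \ne 0$.

Suppose the lemma is false, and fix $d$. We can choose successively nonzero
homogeneous elements $\xi_1, \xi_2, \ldots$ of $\LL$, of increasing degrees,
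each of which commutes with $\LL^{\le d}$ and with its predecessors. Whenever
the chosen element has odd degree and nonzero square, we replace it by its
square. Passing to a subsequence, we may assume that all degrees have the same
parity. The $\xi_i$ span an abelian subalgebra $\fz$, and $U\fz$ is a
polynomial algebra or an exterior algebra on infinitely many variables.

We show that $T(\fz) = 0$. Let $\fz_l$ be the span of $\xi_1, \ldots, \xi_l$,
and recall that $U$ is free over $U\fz$. In the polynomial case $T(\fz_l)$ is
concentrated in homological degree $l$, so the direct limit is zero. In the
exterior case $T(\fz_l)$ is concentrated in homological degree zero, and hence
so is $T(\fz)$. Its dual is $\{u \in U \mid \fz u = 0\}$, which is zero.

Now $\fz$ is a central ideal of the subalgebra $\fh_d$ generated by $\fz$ and
$\LL^{\le d}$, and so $T(\fh_d) = 0$. Every element of $T(\LL)$ comes from a
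finitely generated subalgebra of $\LL$, hence from some $\fh_d$. Therefore
$T(\LL) = 0$, a contradiction.
\end{proof}

\begin{dis}\label{operators}
Fix symbols $\vartheta_1, \ldots, \vartheta_\nu$, each with a negative degree.
By a {\it $\vartheta$-module} we mean a finite dimensional graded $k$-vector
space $M$ on which they act as homogeneous operators of these degrees. No
relations among the operators are imposed. Submodules are graded, and the
operators act on tensor products by the Leibniz rule. We call the elements of
$\bigcap_i \ker \vartheta_i$ {\it invariant}, and we set
$$
h(M) = \dim \bigcap_{i=1}^\nu \ker \vartheta_i \quad \text{and} \quad
\sigma(M) = \sum_{i=1}^\nu \rank \vartheta_i .
$$
Elements of lowest degree are invariant, so $h(M) \ge 1$ if $M \ne 0$. The
number $\sigma$ does not increase when we pass to a quotient. For a submodule
$M' \subseteq M$ and any $\vartheta$-module $M''$ we have
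\begin{gather}
\dim M \le h(M) + \sigma(M), \label{h1}\\
h(M') \le h(M) \le h(M') + h(M/M'), \label{h2}\\
h(M/M') \le h(M) + \nu \dim M', \label{h3}\\
h(M \otimes_k M'') \le h(M) \dim M''. \label{h4}
\end{gather}
The first two are clear. For (\ref{h3}), apply
$(\vartheta_1, \ldots, \vartheta_\nu)$ to the preimage in $M$ of the
invariants of $M/M'$; the result lies in $(M')^\nu$. For (\ref{h4}), filter
$M''$ by submodules with one-dimensional factors and use (\ref{h2}).
\end{dis}

The next lemma is the heart of the argument. In it, the algebra $B$ has a
second grading, called {\it weight}. Subscripts refer to the weight, and $B_+$
is the ideal of elements of positive weight.

\begin{lem}\label{count}
Given $m \ge 2$ and $\nu \ge 1$, there is a real number $\eta > 0$ with the
following property. Let $B$ be a free graded $k$-algebra on finitely many
variables with weights in $\{1, \ldots, m\}$, and let
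$\vartheta_1, \ldots, \vartheta_\nu$ be derivations of $B$ that have negative
degree and preserve weight. Let $\fa \subseteq B_+^2$ be a bihomogeneous ideal
that is stable under these derivations. Let $B_1 \to W$ be a surjection of
$\vartheta$-modules with $t = \dim W \ge 1$. Assume that
\begin{enumerate}
\item $h(W) \le \eta t$, and
\item there is a graded subspace $W' \subseteq B_1$ with
$(W')^m \subseteq \fa$ whose image in $W$ has dimension at least $t/(2m)$.
\end{enumerate}
Then for some $j$ with $2 \le j \le m$, one of the numbers
$\sigma((B_+/B_+^2)_j)$ and $\sigma((\fa/B_+\fa)_j)$ exceeds $\eta t^j$.
\end{lem}

\begin{proof}
Let $0 < \eta \le 1/(2m^2)$. Assume that (1) and (2) hold and that both
numbers are at most $\eta t^j$ for $2 \le j \le m$. We show that $\eta$ is
bounded below by a positive constant depending only on $m$ and $\nu$. The
constants implied by the symbol $O$ depend only on $m$ and $\nu$. Notice that
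$\eta t \ge h(W) \ge 1$.

We first simplify $B$. Factor out the ideal generated by the kernel of
$B_1 \to W$. Then, for $j = 2, \ldots, m$ in turn, factor out the ideal
generated by a submodule of $B_j$ that is maximal among those meeting $B_+^2$
in zero. At each step we factor out a stable ideal generated by part of a set
of free generators, so $B$ remains free. The components of smaller weight do
not change, and all our assumptions persist when $\fa$ and $W'$ are replaced
by their images. We may therefore assume that $B_1 = W$ and, by maximality,
that
\begin{equation}\label{decomp}
\text{every invariant of $B_j$ lies in $E_j := (B_+^2)_j$, \quad for
$2 \le j \le m$.}
\end{equation}

Put $Z_j = (B_+/B_+^2)_j$. For $2 \le j \le m$, the inequalities (\ref{h1})
and (\ref{h3}) together with (\ref{decomp}) give
$$
\dim Z_j \le h(B_j) + \nu \dim E_j + \eta t^j \le (\nu+1)\dim E_j + t^j .
$$
Since $E_j = \sum_{0<i<j} B_iB_{j-i}$, induction on $j$ yields
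\begin{equation}\label{dimB}
\dim B_j = O(t^j) \quad \text{for } 0 \le j \le m .
\end{equation}

Next we show by induction on $j$ that
\begin{equation}\label{hB}
h(B_j) = O(\eta t^j) \quad \text{for } 1 \le j \le m .
\end{equation}
For $j = 1$ this is (1). Let $j \ge 2$, and let $B^{(i)}$ be the subalgebra
generated by the elements of weight at most $i$. It is stable under the
derivations. For $1 \le i < j$ consider the $B^{(i-1)}$-linear derivation
$\nabla : B^{(i)} \to B^{(i)} \otimes_k Z_i$ with $\nabla z = 1 \otimes z$ for
each variable $z$ of weight $i$. It commutes with each $\vartheta_l$. Indeed,
the commutator is a derivation, and it vanishes on the variables because
$E_i \subseteq B^{(i-1)}$. So we have a map of $\vartheta$-modules
$$
\nabla : B^{(i)}_j \longrightarrow B_{j-i} \otimes_k Z_i .
$$
In characteristic zero its kernel is $B^{(i-1)}_j$. In characteristic $p>0$
its kernel is spanned by $B^{(i-1)}_j$ and by certain monomials divisible by
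the $p$-th power of a variable of weight $i$. The number of such monomials is
at most $\dim Z_i \cdot \dim B_{j-pi} = O(t^{j-1}) = O(\eta t^j)$. By
(\ref{h2}), (\ref{h4}), (\ref{dimB}) and the induction hypothesis,
$$
h(B^{(i)}_j) \le h(B^{(i-1)}_j) + O(\eta t^j) + h(B_{j-i})\dim Z_i
\le h(B^{(i-1)}_j) + O(\eta t^j).
$$
As $B^{(0)}_j = 0$ and $B^{(j-1)}_j = E_j$, we obtain $h(E_j) = O(\eta t^j)$.
In view of (\ref{decomp}), this proves (\ref{hB}).

Finally we show by induction that $\dim \fa_j = O(\eta t^j)$ for $j \le m$. We
have $\fa_0 = \fa_1 = 0$. For $j \ge 2$ put
$\fb_j = (B_+\fa)_j = \sum_{i<j} B_{j-i}\fa_i$. Then
$\dim \fb_j = O(\eta t^j)$ by (\ref{dimB}) and the induction hypothesis. Using
(\ref{h1}), (\ref{h2}), (\ref{h3}) and (\ref{hB}), we get
$$
\dim \fa_j/\fb_j \le h(B_j/\fb_j) + \eta t^j
\le h(B_j) + \nu\dim \fb_j + \eta t^j = O(\eta t^j),
$$
as required.

On the other hand, $t' = \dim W'$ satisfies $t' \ge t/(2m) \ge m$. Since $B$
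is free, (2) gives
$$
\dim \fa_m \ge \binom{t'}{m} \ge \Big(\frac{t'}{m}\Big)^m
\ge \frac{t^m}{(2m^2)^m}.
$$
Comparing this with $\dim \fa_m = O(\eta t^m)$ gives the desired lower bound
for $\eta$.
\end{proof}

We apply Lemma \ref{count} to the variables of $C$ whose degrees lie just
above a multiple of a large integer $n$. From now on $m$ is the integer of
Discussion \ref{model}(b).

\begin{lem}\label{window}
Let $\LL$ be an ideal of $\pi$ and write $g_q = \dim \LL^{q+1}$. Let
$\zeta_1, \ldots, \zeta_\nu$ be homogeneous elements of $\LL$ of degree at
most $d$, and let $\eta$ be as in Lemma $\ref{count}$. Let $Y$ be a nonzero
subspace of $\LL^{n+1}$, let $\widetilde Y$ be the smallest subspace of $\LL$
that contains $Y$ and is stable under every $\ad \zeta_i$, and set
$t(u) = \dim \widetilde Y^{\le n+1+u}$. Suppose $b$ is a positive integer
with
$$
n > m^2b + d, \qquad \dim Y \le \eta\, t(b), \qquad t(mb) \le 2m\, t(b).
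$$
Then for some $j$ with $2 \le j \le m$ we have
$$
\nu \sum_{u=0}^{mb+1} g_{jn+u} > \eta\, t(b)^j .
$$
\end{lem}

\begin{proof}
Call an integer $q$ {\it admissible} if $jn \le q \le jn + mb$ for some $j$
with $1 \le j \le m$. Give each variable of such a degree the weight $j$. Let
$B$ be the free algebra on these variables, and let $\rho : C \to B$ be the
algebra map that sends all other variables to zero.

A monomial of $B$ of weight $j'$ has degree between $j'n$ and $j'(n+mb)$.
Since $n > m^2b+d$, this interval meets the interval $[jn-d,\, jn+mb]$, where
$1 \le j \le m$, only if $j' = j$. We deduce the following.

\smallskip

$(*)$ Let $f, f' \in B$ be nonzero and homogeneous with $|f| > 0$, and let
$0 \le e \le d$. If $|f|+|f'|+e$ is admissible, then so is $|f|+e$.

\smallskip

\noindent
Indeed, we may take $f$ and $f'$ to be monomials, of weights $i \ge 1$ and
$i' \ge 0$. If $jn \le |f|+|f'|+e \le jn+mb$, then $i+i' = j$. Since
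$|f| \ge in$ and $|f'| \ge i'n$, we get $in \le |f|+e \le in+mb$.

Write $\theta_i = \theta_{\zeta_i}$ and $\tau_i = \tau_{\zeta_i}$. Let
$\vartheta_i$ be the derivation of $B$ with $\vartheta_i x = \rho\theta_i x$
for each variable $x$ of $B$. It preserves weight, by the remark on intervals.
We claim that
\begin{equation}\label{equiv}
\rho\theta_i f = \vartheta_i\rho f \quad
\text{for every $f \in C$ of admissible degree.}
\end{equation}
This is clear for monomials in the variables of $B$. Any other monomial has
the form $xf'$ with $x$ a variable whose degree is not admissible. Then
$\rho(xf') = 0$ and $\rho\theta_i(xf') = \rho(\theta_ix)\rho(f')$. If the last
product were nonzero, then $(*)$ with $e = |\zeta_i|$ would show that $|x|$ is
admissible. This proves (\ref{equiv}).

Let $\fa \subseteq B_+^2$ be the ideal generated by the elements
$\rho\partial x$, where $x \in X$ and $|x|-1$ is admissible. These generators
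are bihomogeneous. Let $f \in C$ be homogeneous with $|f|-1$ admissible. The
Leibniz rule and $(*)$ with $e=0$ show that $\rho\partial f \in \fa$, and that
$\rho\partial f \in B_+\fa$ if $f \in \n^2$. For a generator $\rho\partial x$
of $\fa$, the element $\vartheta_i\rho\partial x$ is zero or has admissible
degree, and (\ref{equiv}) gives
$$
\vartheta_i \rho\partial x = \pm\rho\partial\theta_i x
\equiv \pm\rho\partial\tau_i x \pmod{B_+\fa}.
$$
Thus $\fa$ is stable under $\vartheta_i$, and the actions of $\vartheta_i$ on
$B_+/B_+^2$ and on $\fa/B_+\fa$ are both induced, up to sign, by $\tau_i$. The
restriction of $\tau_i$ to $kX_q$ has rank at most $g_q$, because its
transpose is $\pm\ad\zeta_i$ and takes values in $\LL^{q+1}$. Hence
$\sigma((B_+/B_+^2)_j)$ and $\sigma((\fa/B_+\fa)_j)$ are both at most
$\nu\sum_{u=0}^{mb+1} g_{jn+u}$.

It remains to check the hypotheses of Lemma \ref{count}. Let $W$ be the
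quotient of $B_1 = \bigoplus_{u=0}^{mb} kX_{n+u}$ by the annihilator of
$\widetilde Y$. It is a $\vartheta$-module of dimension $t(mb)$, dual to
$\widetilde Y^{\le n+1+mb}$. Its invariants are the functionals that vanish on
$\sum_i [\zeta_i, \widetilde Y]$ in these degrees. Therefore
$h(W) = \dim Y \le \eta\, t(mb)$. Let $W' = \bigoplus_{u=0}^{b} kX_{n+u}$. Its
image in $W$ has dimension $t(b) \ge t(mb)/(2m)$. The elements of $W'$ are
cycles in $C/(X_{<n})$, because $\partial C \subseteq \n^2$ and $b < n$. A
product of $m$ variables from $W'$ has admissible degree, and it is a boundary
in $C/(X_{<n})$ by Discussion \ref{model}(b). Hence $(W')^m \subseteq \fa$.
The assertion now follows from Lemma \ref{count}, since $t(mb) \ge t(b)$.
\end{proof}

\begin{thm}\label{growth}
Let $I$ be a proper ideal of finite projective dimension in a Noetherian local
ring $R$, and let $\LL$ be an ideal of the homotopy Lie algebra of
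$R \to R/I$. The following are equivalent$:$
\begin{enumerate}
\item $\LL$ is finite dimensional.
\item $\limsup_{q \to \infty} (\dim \LL^q)^{1/q} \le 1$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2). Assume that (2) holds and (1) fails, and write
$g_q = \dim \LL^{q+1}$. Let $d$ be as in Lemma \ref{central}, let
$\zeta_1, \ldots, \zeta_\nu$ be a homogeneous basis of $\LL^{\le d}$, and let
$\eta$ be as in Lemma \ref{count}.

Let $a \ge 1/\eta$ be an integer, and let $n \ge d$ be such that $g_n \ne 0$.
The operators $\ad\zeta_i$ have no common kernel on $\LL^{>d}$. So on any
subspace of $\LL^q$ with $q > d$, one of them has rank at least $1/\nu$ times
the dimension of the subspace. Applying this $a$ times, we find a subspace
$Y \subseteq \LL^{n+1}$ of dimension $s \ge g_n/\nu^a$ on which some composite
of $a$ of these operators is injective. In the notation of Lemma \ref{window},
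it follows that $t(ad) \ge as$.

Let $c \ge 1$ be a real number, choose an integer $l$ with $2^l > 2cd$, and
put $w = adm^l$. Suppose that
\begin{equation}\label{hyp}
n > mw + d \quad \text{and} \quad g_{n+u} \le cs \ \text{ for } 0 \le u \le w .
\end{equation}
Then $t(w) \le 2wcs < (2m)^l as \le (2m)^l\, t(ad)$. Hence
$t(mb) \le 2m\,t(b)$ for some $b = adm^i$ with $0 \le i < l$. Also
$t(b) \ge as \ge s/\eta$. By Lemma \ref{window}, (\ref{hyp}) therefore implies
\begin{equation}\label{concl}
\nu \sum_{u=0}^{w+1} g_{jn+u} > \eta\, (as)^j \quad
\text{for some $j$ with } 2 \le j \le m .
\end{equation}

First assume that the sequence $(g_q)$ is bounded. Let $c$ be its maximum and
fix $l$. For each $a$, condition (\ref{hyp}) holds for every large $n$ with
$g_n \ne 0$. Now (\ref{concl}) gives $\nu c\,(adm^l+2) > \eta a^2$, which is
false for large $a$.

Now assume that $(g_q)$ is unbounded. Fix $a$, put $c = 2\nu^a$, and fix $l$
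and $w$. Let $z$ be a real number with $0<z<1$ and $z^{w+1} \ge 1/2$. By (2),
the sequence $g_qz^q$ attains a maximum $\gamma$, say at $q = n$. As $z$ tends
to $1$, the number $\gamma$ tends to infinity, and so does $n$, because
$g_n \ge \gamma$. For $j \ge 1$ and $0 \le u \le w+1$ we have
$$
g_{jn+u} \le \gamma z^{-jn-u} \le 2\gamma^{1-j} g_n^{\,j} .
$$
The case $j = 1$ shows that (\ref{hyp}) holds when $z$ is close to $1$. We may
also assume $\gamma \ge 1$. Then (\ref{concl}) and the inequality
$s \ge g_n/\nu^a$ give
$$
2\nu(w+2)/\gamma > \eta\, \nu^{-am},
$$
which is false for large $\gamma$. This completes the proof.
\end{proof}

\section{The complete intersection property and the components of $G(I)$}

We can now prove the theorem on which all our applications rest. When $N$ is
free, it amounts to the theorem of Vasconcelos \cite{V1} on free summands of
the conormal module.

\begin{thm}\label{main}
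Let $(R,\m,k)$ be a Noetherian local ring, let $I \subseteq \m$ be an ideal of
finite projective dimension, and put $S = R/I$. Let $N$ be a finitely
generated $S$-module with $\curv_S N \le 1$, let $\alpha : I/I^2 \to N$ be
$S$-linear, and let $r = \rank_k(\alpha \otimes_S k)$. Then there is an
$R$-regular sequence $a_1, \ldots, a_r$ in $I$ such that
\begin{enumerate}
\item the classes of $\alpha(a_1), \ldots, \alpha(a_r)$ form a basis of the
image of $\alpha \otimes_S k$, and
\item $S$ has finite projective dimension over $R/(a_1, \ldots, a_r)$.
\end{enumerate}
In particular $r \le \grade I$, and if equality holds, then
$I = (a_1, \ldots, a_r)$.
\end{thm}

\begin{proof}
We first prove the following claim. If $a_1, \ldots, a_i$ is an $R$-regular
sequence in $I$ and $\alpha(a_1), \ldots, \alpha(a_i)$ are linearly
independent in $N/\m N$, then $S$ has finite projective dimension over
$R' = R/(a_1, \ldots, a_i)$.

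Choose $\psi_1, \ldots, \psi_i \in \Hom_S(N,k)$ so that the matrix
$(\psi_j\alpha(a_l))$ is the identity. Extend $a_1, \ldots, a_i$ to a minimal
generating set of $I$ by elements on which every $\psi_j\alpha$ vanishes.
Build the minimal model $A = R[X]$ on this generating set, with
$\partial x_j = a_j$. The element $\zeta_j$ of the dual basis that corresponds
to $x_j$ is the functional $x \mapsto \psi_j\alpha(\partial_A x)$. It therefore
lies in the ideal $\LL$ of Proposition \ref{ideal}. Since $\curv_S N \le 1$,
part (2) of that proposition and Theorem \ref{growth} show that $\LL$ is
finite dimensional. The operator $\ad\zeta_j$ raises degrees and takes values
in $\LL$, so it is nilpotent. By Proposition \ref{wang}, the homology of
$C/(x_1, \ldots, x_i)$ is finite dimensional.

The Koszul complex $R[x_1, \ldots, x_i]$ resolves $R'$, and $A$ is semifree
over it. Hence $A' = R' \otimes_{R[x_1, \ldots, x_i]} A$ is a free resolution
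of $S$ over $R'$. Since $k \otimes_{R'} A' = C/(x_1, \ldots, x_i)$, the space
$\Tor^{R'}(k,S)$ is finite dimensional. This proves the claim.

We now choose the $a_i$ one at a time. Suppose that $0 \le i < r$ and that
$a_1, \ldots, a_i$ are as in the claim. Choose $f \in I$ so that
$\alpha(a_1), \ldots, \alpha(a_i), \alpha(f)$ are linearly independent in
$N/\m N$. The ideal $IR'$ is nonzero and has finite projective dimension over
$R'$, so it contains a regular element \cite[Cor.1.4.7]{BH}. Hence so does
$\m IR'$. By prime avoidance \cite[Exercise 16.8]{M}, some
$a_{i+1} \in f + \m I$ is regular on $R'$. This completes the construction and
proves (1) and (2).

If $r = \grade I$, then $I/(a_1, \ldots, a_r)$ is an ideal of grade zero and
of finite projective dimension in $R/(a_1, \ldots, a_r)$. It is zero, again by
\cite[Cor.1.4.7]{BH}.
\end{proof}

\begin{remark}
If $\pd_S N < \infty$, then $\LL$ is finite dimensional by Proposition
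\ref{ideal} alone. Thus the statements about finite projective dimension in
this paper, including Corollary \ref{vasconcelos}, do not depend on Section 3.
\end{remark}

Present $G(I)$ as a quotient of a polynomial ring over $S$ by means of a
minimal generating set of $I$. As in \cite{HKU}, the ring $G(I)$ is a
{\it relative complete intersection} if the defining ideal is generated by a
homogeneous regular sequence. A bar over an ideal denotes integral closure.

\begin{thm}\label{conormal}
Let $(R,\m)$ be a Noetherian local ring, let $I \subseteq \m$ be an ideal of
finite projective dimension, and put $S = R/I$. The following are
equivalent$:$
\begin{enumerate}
\item $I$ is generated by a regular sequence.
\item $G(I)$ is a relative complete intersection.
\item $\pd_S (I^n/I^{n+1}) < \infty$ for some $n \ge 1$.
\item $\curv_S (I^n/I^{n+1}) \le 1$ for some $n \ge 1$.
\item For some $n \ge 1$ there are ideals $F' \subseteq F$ with
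$I^n \subseteq F \subseteq \overline{I^n}$ and
$IF \subseteq F' \subseteq \overline{I^{n+1}}$ such that
$\curv_S(F/F') \le 1$.
\end{enumerate}
\end{thm}

\begin{proof}
$(1) \implies (2)$: In this case $G(I)$ is a polynomial ring over $S$.

$(2) \implies (3)$: The components of the Koszul complex on the defining
equations of $G(I)$ are finite free resolutions over $S$ of the modules
$I^n/I^{n+1}$.

The implications $(3) \implies (4) \implies (5)$ are clear.

$(5) \implies (1)$: We may assume $I \ne 0$. Let $u_1, \ldots, u_e$ generate
$I^{n-1}$ and define
$$
\alpha : I/I^2 \longrightarrow (F/F')^e, \qquad
f \longmapsto (fu_1, \ldots, fu_e).
$$
The target has curvature at most one. Let $J = (a_1, \ldots, a_r)$ be the
ideal provided by Theorem \ref{main}. By part (1) of that theorem,
$$
I^n \subseteq JI^{n-1} + \m F + F' \subseteq JI^{n-1} + \overline{\m I^n}.
$$
Hence $JI^{n-1} + \m I^n$ is a reduction of $I^n$. By Nakayama's lemma, so is
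$JI^{n-1}$. Thus $J$ and $I$ have the same radical, and $r = \grade I$.
Theorem \ref{main} gives $I = J$.
\end{proof}

Condition (5) applies to the quotients
$\overline{I^n}/\overline{I^{n+1}}$, and also to the quotients of the
Ratliff-Rush filtration when $I \ne 0$. Notice that in a regular local ring
the theorem covers every proper ideal.

For ideals of infinite projective dimension there is still a bound on the
number of generators. For $n = 1$ it extends Lech's bound \cite{L} for ideals
with free conormal module. We write $\mu$ for the minimal number of generators
and $\edim R = \mu(\m)$.

\begin{cor}\label{lech}
Let $(R,\m,k)$ be a Noetherian local ring, let $I \subseteq \m$ be any ideal,
and put $S = R/I$. If $\curv_S(I^n/I^{n+1}) \le 1$ for some $n \ge 1$, then
$I^n = J^n$ for an ideal $J \subseteq I$ with
$$
\mu(J) \le \edim R - \dim S .
$$
If $S$ is not a complete intersection, the inequality can be taken to be
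strict.
\end{cor}

\begin{proof}
Let $u_1, \ldots, u_e$ generate $I^{n-1}$, define
$\alpha : I/I^2 \to (I^n/I^{n+1})^e$ as in the last proof, and let $r$ be the
rank of $\alpha \otimes_S k$. Then $I = J + I'$, where $\mu(J) = r$ and
$I'I^{n-1} \subseteq \m I^n$. Hence $I^n = J^n$ by Nakayama's lemma.

To bound $r$ we may assume that $R$ is complete. Write $R$ as a quotient of a
regular local ring $Q$ of dimension $\edim R$, and let $\fb$ be the kernel of
$Q \to S$. Then $\grade \fb = \edim R - \dim S$. Now apply Theorem \ref{main}
to the ideal $\fb$ of $Q$ and to the composite of $\alpha$ with the surjection
$\fb/\fb^2 \to I/I^2$.
\end{proof}

\begin{exam}
Let $R = k[[t^4,t^9,t^{10}]]$ and $I = (t^8,t^9,t^{10})$. By
\cite[Ex.2.5]{HKU}, the ring $G(I)$ is a relative complete intersection and
every $I^n/I^{n+1}$ is free, although $I$ is not principal. So the finiteness
of $\pd_R I$ is needed in Theorem \ref{conormal}. Here
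$\mu(I) = 3 = \edim R$, so the bound of Corollary \ref{lech} is attained for
$n = 1$.
\end{exam}

\section{The complete intersection property and the module of differentials}

We begin with a statement over an arbitrary Noetherian base ring $K$. Its
hypothesis $\pd_R S < \infty$ holds automatically if $K$ is a field or, more
generally, a regular ring.

\begin{thm}\label{differentials}
Let $K$ be a Noetherian ring, let $(R,\m,k)$ be a localization of
$K[T_1, \ldots, T_v]$ at a prime ideal, and let $S = R/I$ with
$\pd_R S < \infty$. Assume that $S$ is smooth over $K$ at some prime $\p$.
Write $\Omega = \Omega_{S/K}$, and let $d$ be the rank of the free module
$\Omega_\p$. Then $I$ is generated by a regular sequence, provided one of the
following $S$-modules has curvature at most one$:$
\begin{enumerate}
\item $\bigwedge^n \Omega$, for some $n$ with $1 \le n \le d+1$,
\item $\Sym^n \Omega$, for some $n \ge 1$,
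\item the Jacobian ideal $\Fitt_d(\Omega)$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $c = v-d$ and $E = \Omega_{R/K} \otimes_R S \cong S^v$. Then $\Omega$ is
the cokernel of the map $I/I^2 \to E$ given by $f \mapsto \mathrm{d}f$. By
smoothness this map is split injective at $\p$. Hence $I_\p$ is generated by
$c$ elements, and $\grade I \le c$. By Theorem \ref{main} it suffices to find
a map $\alpha$ from $I/I^2$ to a module of curvature at most one such that
$r = \rank_k(\alpha \otimes_S k)$ is at least $c$.

(1) Let $N$ be the kernel of $\bigwedge^n E \to \bigwedge^n \Omega$. As
$\bigwedge^n E$ is free, $\curv_S N \le 1$. Let $\omega_1, \ldots, \omega_e$ be
a basis of $\bigwedge^{n-1}E$. Then $N$ is generated by the elements
$\mathrm{d}f \wedge \omega_j$ with $f \in I$. Define
$$
\alpha : I/I^2 \longrightarrow N^e, \qquad
f \longmapsto (\mathrm{d}f \wedge \omega_1, \ldots, \mathrm{d}f \wedge \omega_e),
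$$
and let $a_1, \ldots, a_r$ be as in Theorem \ref{main}. By part (1) of that
theorem and Nakayama's lemma, the elements $\mathrm{d}a_i \wedge \omega_j$
generate $N$. In other words, the module
$\Omega' = E/(\mathrm{d}a_1, \ldots, \mathrm{d}a_r)$ satisfies
$\bigwedge^n \Omega' \cong \bigwedge^n \Omega$. Let $d' = \mu(\Omega'_\p)$.
Then $d' \ge d$ and $\binom{d'}{n} = \binom{d}{n}$. Since $1 \le n \le d+1$,
this forces $d' = d$. As $d' \ge v-r$, we obtain $r \ge c$.

(2) The same argument with symmetric powers gives
$\binom{d'+n-1}{n} = \binom{d+n-1}{n}$, and again $d' = d$.

(3) We may assume $c \ge 1$. The ideal $N = \Fitt_d(\Omega)$ is nonzero,
because $N_\p = S_\p$. It is generated by the $c \times c$ minors of a Jacobian
matrix of $I$. Choose $f_1, \ldots, f_c \in I$ and $c$ of the variables so that
the corresponding minor $\Delta(f_1, \ldots, f_c)$ does not lie in $\m N$. Let
$\alpha : I/I^2 \to N^c$ be the map whose $i$-th component sends $f$ to
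$\Delta(f_1, \ldots, f_{i-1}, f, f_{i+1}, \ldots, f_c)$. Then $\alpha(f_i)$ has
the entry $\Delta(f_1, \ldots, f_c)$ in position $i$ and zero elsewhere. Hence
$r \ge c$.
\end{proof}

Over a field of characteristic zero, the assertion about $\Omega$ needs no
smoothness assumption.

\begin{thm}\label{field}
Let $S$ be a local algebra essentially of finite type over a field $K$. Assume
that $K$ has characteristic zero or that $S$ is smooth over $K$ at some prime.
The following are equivalent$:$
\begin{enumerate}
\item $S$ is a complete intersection.
\item The Betti numbers of $\Omega_{S/K}$ are bounded by a polynomial.
\item $\curv_S \Omega_{S/K} \le 1$.
\end{enumerate}
\end{thm}

\begin{proof}
Gulliksen's theorem, see \cite[Chapter 9]{A2}, shows that (1) implies (2), and
clearly (2) implies (3). If $S$ is smooth at some prime, then (3) implies (1)
by Theorem \ref{differentials}.

Assume (3) holds and $K$ has characteristic zero. Write $S = R/I$, where
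$(R,\m)$ is a localization of a polynomial ring over $K$. Let $N$ be the kernel
of $\Omega_{R/K} \otimes_R S \to \Omega_{S/K}$. Then $\curv_S N \le 1$, and
$f \mapsto \mathrm{d}f$ defines a surjection $\alpha : I/I^2 \to N$. Let
$J = (a_1, \ldots, a_r)$ be as in Theorem \ref{main}. The $\alpha(a_i)$
generate $N$, and therefore
$$
I = J + I', \quad \text{where} \quad
I' = \{ f \in I \mid \mathrm{d}f \in I\Omega_{R/K} \}.
$$

Write $\widehat R = k[[y_1, \ldots, y_e]]$ with a coefficient field $k$ that
contains $K$. The partial derivatives restrict to $K$-derivations from $R$ to
$\widehat R$. Hence $\partial f/\partial y_i \in I\widehat R$ for every
$f \in I'$. In characteristic zero, a power series $f$ without constant term
is integral over the ideal generated by the elements
$y_i\,\partial f/\partial y_i$, see \cite[Thm.7.1.5]{HS}. It follows that
$I' \subseteq \overline{\m I\widehat R} \cap R = \overline{\m I}$. Thus
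$J + \m I$ is a reduction of $I$, and so is $J$. Hence $r = \grade I$, and
$I = J$ by Theorem \ref{main}.
\end{proof}

The case of characteristic zero in the next corollary is the conjecture of
Vasconcelos \cite{V2}. The other case includes all reduced algebras over
perfect fields.

\begin{cor}\label{vasconcelos}
Let $S$ be a local algebra essentially of finite type over a field $K$. Assume
that $K$ has characteristic zero or that $S$ is smooth over $K$ at its minimal
primes. The following are equivalent$:$
\begin{enumerate}
\item $\pd_S \Omega_{S/K} < \infty$.
\item $S$ is a reduced complete intersection.
\item $\pd_S \Omega_{S/K} \le 1$.
\end{enumerate}
\end{cor}

\begin{proof}
$(1) \implies (2)$: By Theorem \ref{field}, the ring $S$ is a complete
intersection. In particular it has no embedded primes. At each minimal prime,
$\Omega_{S/K}$ is free by the Auslander-Buchsbaum formula, and in
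characteristic zero this implies smoothness \cite[Section 7]{K}. Thus in
either case $S$ is smooth at its associated primes, and so it is reduced.

$(2) \implies (3)$: Write $S = R/I$ as in the last proof. In either case $S$
is smooth at its associated primes. Hence the map of free modules
$I/I^2 \to \Omega_{R/K} \otimes_R S$ is injective.

The implication $(3) \implies (1)$ is clear.
\end{proof}

\begin{exam}
Let $K$ be a field of characteristic $p > 0$ and let
$S = K[x,y]/(x^p,y^p)^2$. Then $\Omega_{S/K}$ is free of rank two, while $S$ is
not a complete intersection. So the smoothness assumption in Theorem
\ref{field} cannot be dropped in positive characteristic.
\end{exam}

Our arguments show that certain curvatures exceed one, but they do not
determine them. The curvature of a finitely generated $S$-module is at most
that of the residue field. We do not know the answer to the following
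question; for $n = 1$ compare \cite[Section 8.5]{A2}.

\begin{ques}
Let $(R,\m,k)$ be a regular local ring, and assume that $S = R/I$ is not a
complete intersection. Is $\curv_S(I^n/I^{n+1}) = \curv_S k$ for every
$n \ge 1$?
\end{ques}

\end{document}
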